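\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,urlcolor=black,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\Sq}{{\rm Sq}}
\newcommand{\lev}[1]{\langle #1\rangle}
\newcommand{\bd}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Ext}{Ext}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On the chromatic height of the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the chromatic filtration of the $2$-primary stable homotopy groups of spheres is infinite. In fact, all but a vanishing fraction of the composition factors of the first $n$ stems have chromatic height at least $c\log n$.

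We also show that the order of the cohomology operations needed to detect a typical composition factor lies between $n^c$ and $n^{1-c}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\pi_m$ for the $m$-th homotopy group of the $2$-local sphere spectrum $S$. There are two standard ways to approach these groups in stages.

The first uses cohomology operations of increasing order. The Steenrod algebra $A$ gives the $E_2$-term of the Adams spectral sequence. The secondary Steenrod algebra of Baues \cite{baues}, which Nassau \cite{nassau} made explicit, gives the $E_3$-term, and the pattern continues in higher orders \cite{chua}. Operations of order less than $s$ detect the quotient of $\pi_m$ by its Adams filtration $F^s\pi_m$.

The second is chromatic. An element of $\pi_m$ has \emph{height at least $h$} if it factors through a finite spectrum of type at least $h$. These elements form a subgroup $C^h\pi_m$, namely the kernel of $\pi_m\to\pi_mL^f_{h-1}S$, where $L^f_{h-1}$ is the finite localization of \cite{finloc}. The chromatic convergence theorem \cite[7.5.7]{orange} implies that every nonzero element has finite height.

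In this paper we ask how far one has to go in either direction before a substantial part of the stable stems has been seen. Let
\[
  \Pi(n)=\bigoplus_{0<m\le n}\pi_m .
\]
We measure a finite $2$-group $G$ by its length $\ell(G)=\log|G|$. All logarithms are to the base $2$. Our main result is this:

\begin{thm}\label{main}
Let $c=10^{-4}$. For all sufficiently large $n$, each of the groups
\[
  \Pi(n)/C^{\lceil c\log n\rceil}\Pi(n),\qquad
  \Pi(n)/F^{\lceil n^c\rceil}\Pi(n),\qquad
  F^{\lceil n^{1-c}\rceil}\Pi(n)
\]
has length at most $2^{-c(\log n)^3}\cdot\ell(\Pi(n))$.
\end{thm}

So the localizations $L_h^fS$ of bounded height see almost nothing of the stable stems. The same is then true of every $L^f_h$-local theory, such as $K(h)$, $T(h)$ or a higher real $K$-theory.

\begin{coro}\label{infinite}
None of the maps $\pi_*S\to\pi_*L_h^fS$ is injective. For infinitely many $h$ there is an element $\alpha\in\pi_*S$ of height exactly $h$. Such an $\alpha$ is $v_h$-periodic: it factors through a map $u:X\to S$ with $X$ finite of type $h$, and $u\circ v^e\ne0$ for every $v_h$-self map $v$ of $X$ and every $e$.
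\end{coro}

Explicit periodic families in the sphere, such as the Greek letter families, are known to be nonzero only at small heights. To our knowledge it was open whether infinitely many heights occur at a fixed prime.

The heart of the matter is an upper bound which is uniform in the height.

\begin{thm}\label{upper}
Let $2\le h\le L$ and $n\le 2^L$. Then
\[
  \ell\big(\Pi(n)/C^h\Pi(n)\big)\le 2^{125\,hL^2}.
\]
The same bound holds for $\ell(F^s\Pi(n))$ if $s>(n+h2^{h+1})/(2^h-2)$.
\end{thm}

This has to be compared with $\ell(\Pi(n))$, whose logarithm is at least of the order $(\log n)^3$.

Here is the reason for the exponent $hL^2$. In stems up to $2^L$ the May spectral sequence has about $L^2/2$ generators $\xi_t^{2^j}$. Each of them contributes a factor $2^{O(L)}$, which gives the bound $2^{O(L^3)}$ of Burklund \cite{burklund}. At height less than $h$, however, some generator $x$ with $t+j\le h$ is invertible, and a power of $x$ kills all generators with $j\ge h$. For example, in the cohomology of $A_*/(\xi_1^2)$ one has
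\[
  [\xi_1]\,[\xi_2^2]=0,\qquad [\xi_1]^2[\xi_2^4]=0,\qquad [\xi_1]^4[\xi_2^8]=0,\quad\ldots
\]
Only $O(hL)$ generators remain. We use Gysin sequences to turn this observation into an estimate that does not depend on the periods of any self maps. Those periods we cannot control.

The closest earlier work is \cite{burklund}, where the size of the Adams $E_2$-term is determined and the size of the stable stems is related to the failure of the telescope conjecture. That conjecture is now known to be false \cite{bhls}, so $L_h^fS$ cannot be replaced by the more accessible $L_hS$. Several of our tools are borrowed. The relations above underlie the localized $\Ext$ computations of Miller \cite{miller} and of Mahowald, Ravenel and Shick \cite{mrs}, as well as the work of Lin \cite{lin} and Palmieri \cite{palmieri} on nilpotence in the cohomology of $A$. Our self maps are constructed by the method of Hopkins and Smith \cite{hs}, in the form in which Palmieri \cite{palmieri} and A.~Krause \cite{krause} apply it to all slopes.

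We work at the prime $2$ only. Our estimates concern sums of stems and not individual ones, and we do not decide whether every height occurs. The constants have not been optimized.

The paper is organized as follows. Section~\ref{secalg} contains the algebra that we need about quotients of $A_*$. In section~\ref{secU} we construct a synthetic spectrum $T$ which accounts for all elements of height less than $h$. We estimate its size in section~\ref{secT} and deduce the Theorems. The appendix derives the required lower bound for $\ell(\Pi(n))$ from the Thom spectra $y(k)$ of \cite{mahowald,mrs}.

\section{The cohomology of quotients of \texorpdfstring{$A_*$}{A}}\label{secalg}

\subsection{Definitions}
Recall that $A_*=\FF_2[\xi_1,\xi_2,\ldots]$ with $\Delta\xi_t=\sum_i\xi_{t-i}^{2^i}\otimes\xi_i$. We call the elements $z=\xi_t^{2^j}$ with $t\ge1$, $j\ge0$ the \emph{generators}. Such a $z$ has \emph{level} $t+j$ and \emph{stem}
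\[
  d(z)=2^{t+j}-2^j-1 .
\]
The stems in level $l$ lie in $[2^{l-1}-1,\,2^l-2]$ and increase with $t$. In particular, different generators have different stems.

A quotient Hopf algebra $\Gamma$ of $A_*$ is \emph{admissible} if it is obtained by killing a set of generators. The generators \emph{of $\Gamma$} are those which remain nonzero. We let $\Gamma\lev h$ be the quotient of $\Gamma$ by all generators of level greater than $h$, and $\Gamma[\rho]$ the quotient by all $\xi_t^{2^\rho}$. Both are admissible. The finite quotient $A\lev h:=A_*\lev h$ is dual to $A(h-1)$.

Let $\cD(\Gamma)$ be the stable category of $\Gamma$-comodules, that is, the ind-completion of the bounded derived category of finite comodules. For finite $\Gamma$ this is the homotopy category of complexes of injective comodules. Its compact objects are dualizable and are built from shifts of $\FF_2$. For $X\in\cD(\Gamma)$ and a bidegree $\beta=(m,s)$ we write
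\[
  H^{\beta}(\Gamma;X)=\Ext_\Gamma^{s,m+s}(\FF_2,X).
\]
Restriction to a quotient $\Gamma'$ is symmetric monoidal and preserves colimits. We suppress it from the notation. One has
\[
  H^*(\Gamma';X)=H^*\big(\Gamma;(\Gamma\,\square_{\Gamma'}\FF_2)\otimes X\big).
\]
In particular, there is an exact sequence
\begin{equation}\label{restr}
\begin{split}
  H^{m+1,s-1}(A_*;Q_r\otimes X)&\to H^{m,s}(A_*;X)\\
  &\to H^{m,s}(A\lev r;X)\to H^{m,s}(A_*;Q_r\otimes X)
\end{split}
\end{equation}
where $Q_r=(A_*\square_{A\lev r}\FF_2)/\FF_2$ is filtered by copies of $\FF_2$ in degrees at least $2^r$.

A generator $z$ of $\Gamma$ is \emph{removable} if it is primitive in $\Gamma$ and $z^2=0$. It then defines a class $[z]\in H^*(\Gamma;\FF_2)$ of bidegree $\bd z=(d(z),1)$. We extend $\bd{-}$ additively to formal monomials in the generators.

\begin{lemma}\label{gysin}
Let $z$ be removable in $\Gamma$ and let $\Gamma'=\Gamma/(z)$. The kernel of $H^*(\Gamma;X)\to H^*(\Gamma';X)$ is $[z]\cdot H^*(\Gamma;X)$. For every $E\ge1$,
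\begin{align}
  \dim H^\beta(\Gamma;X)&\le\dim [z]^EH^{\beta-E\bd z}(\Gamma;X)
     +\sum_{0\le e<E}\dim H^{\beta-e\bd z}(\Gamma';X),\label{back}\\
  \dim H^\beta(\Gamma;X)&\le\dim [z]^EH^{\beta}(\Gamma;X)
     +\sum_{0\le e<E}\dim H^{\beta+e\bd z+(d(z)+1,0)}(\Gamma';X).\label{forth}
\end{align}
\end{lemma}
\begin{proof}
The comodule $\Gamma\,\square_{\Gamma'}\FF_2$ is spanned by $1$ and $z$. With $d=d(z)$ this gives the exact sequence
\begin{multline*}
  H^{m-d,s-1}(\Gamma;X)\xrightarrow{[z]}H^{m,s}(\Gamma;X)\to H^{m,s}(\Gamma';X)\\
  \to H^{m-d-1,s}(\Gamma;X)\xrightarrow{[z]}H^{m-1,s+1}(\Gamma;X).
\end{multline*}
It bounds the cokernel and the kernel of $[z]$. The two inequalities follow by using these bounds $E$ times.
\end{proof}

\begin{lemma}\label{dominate}
Let $\Gamma$ be finite admissible and let $h\ge0$. Assume that
\[
  H^{\beta-E\bd z}(\Gamma';X)=0\quad\text{for $E\gg0$}
\]
for every $\beta$, every admissible quotient $\Gamma'$ of $\Gamma$ and every generator $z$ of level greater than $h$. This holds, for example, if $X$ is compact. Then
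\[
  \dim H^\beta(\Gamma;X)\le\sum_\mu\dim H^{\beta-\bd\mu}(\Gamma\lev h;X),
\]
where $\mu$ runs through the formal monomials in the generators of $\Gamma$ of level greater than $h$.
\end{lemma}
\begin{proof}
If $\Gamma\neq\Gamma\lev h$, choose among these generators $z=\xi_t^{2^j}$ with $t$ minimal and then $j$ maximal. For $0<i<t$ the element $\xi_{t-i}^{2^{j+i}}$ has the same level as $z$, so it vanishes in $\Gamma$. Hence $z$ is removable. Now apply \eqref{back} with large $E$ and use induction. For compact $X$ the assumption holds because $H^{m,s}=0$ for $s\ll0$.
\end{proof}

For $h=0$ and $X=\FF_2$ this is the usual bound by the May $E_1$-term.

\subsection{A relation}
The following Lemma is responsible for the saving in Theorem~\ref{upper}.

\begin{lemma}\label{pivot}
Let $\Gamma$ be an admissible quotient of $A\lev r$ with $\xi_1=\cdots=\xi_{t-1}=0$. Let $x=\xi_t^{2^j}$ be removable in $\Gamma$ and put $\rho=t+j$. Then for every $X\in\cD(\Gamma)$ the class $[x]^{r2^r}$ annihilates the kernel of
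\[
  H^*(\Gamma;X)\to H^*(\Gamma[\rho];X).
\]
\end{lemma}
\begin{proof}
Let $\Gamma_k=\Gamma/(\xi_i^{2^\rho}: i<k)$. Since $x^2=0$ we have $\Gamma_{t+1}=\Gamma$, and clearly $\Gamma_{r+1}=\Gamma[\rho]$. Fix $t<k\le r$ and work in $\Gamma_k$. There the elements $z_a=\xi_k^{2^{\rho+a}}$, $a\ge0$, are primitive. Consider the reduced coproduct
\[
  \overline\Delta\,\xi_{k+t}^{2^j}=\sum_{0<i<k+t}\xi_{k+t-i}^{2^{j+i}}\otimes\xi_i^{2^j}.
\]
For $i<t$ the right factor is zero. For $i>t$ the left factor is zero. So only $z_0\otimes x$ is left, and $[z_0][x]=0$ in $H^*(\Gamma_k;\FF_2)$.

We now use the Steenrod operations on this cohomology ring \cite{may}. They satisfy the Cartan formula, and for a primitive $y$ the total operation is $\Sq[y]=[y^2]+[y]^2$. Since $x^2=0$ we find
\[
  \Sq^{2^a}\big([z_a][x]^{2^a}\big)=[z_{a+1}][x]^{2^{a+1}}.
\]
Hence $[z_a][x]^{2^a}=0$ for all $a$.

One passes from $\Gamma_k$ to $\Gamma_{k+1}$ by removing the nonzero $z_a$ in decreasing order. They all have $a<r$. By Lemma~\ref{gysin}, the kernel of restriction in the step that removes $z_a$ is annihilated by $[x]^{2^a}$.

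Restriction is linear over $[x]$. So if $[x]^e$ and $[x]^{e'}$ annihilate the kernels of two consecutive restrictions, then $[x]^{e+e'}$ annihilates the kernel of their composite. The sum of all the exponents is less than $r2^r$.
\end{proof}

\section{The construction of \texorpdfstring{$T$}{T}}\label{secU}

\subsection{Synthetic spectra}
We use the $2$-local category of $H\FF_2$-synthetic spectra. The following facts can be found in \cite{pst} and \cite[\S9, App.~A]{bhs}.

It is a stable, presentably symmetric monoidal category with unit $\bS$, and it receives a functor $\nu$ from spectra. It is generated by compact invertible spheres $S^{m,s}$ with $\Sigma S^{m,s}=S^{m+1,s-1}$. There is a class $\lambda\in\pi_{0,-1}\bS$ with these properties:
\begin{enumerate}
\item Inverting $\lambda$ is a symmetric monoidal, colimit preserving functor to $2$-local spectra with $\lambda^{-1}\nu Y=Y$. The image of $\pi_{m,s}\bS$ in $\pi_m$ is $F^s\pi_m$.
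\item Reduction mod $\lambda$ is a symmetric monoidal, colimit preserving functor $X\mapsto\bar X$ to $\cD(A_*)$ which sends $\nu Y$ to $H_*Y$. There is a long exact sequence
\[
  \cdots\to\pi_{m,s+1}X\xrightarrow{\lambda}\pi_{m,s}X\to H^{m,s}(A_*;\bar X)\to\cdots.
\]
The associated Bockstein spectral sequence is multiplicative if $X$ is an algebra.
\item There is a class $\tilde2\in\pi_{0,1}\bS$ with reduction $[\xi_1]$ and cofibre $\nu(S/2)$.
\item If $Y$ is bounded below and $2$-complete, then $\nu Y$ is $\lambda$-complete.
\end{enumerate}
We say that $X$ is \emph{finite} if it lies in the thick subcategory generated by the spheres. It is \emph{finite torsion} if it lies in the thick subcategory generated by the bigraded shifts of $\nu(S/2)$. Finite torsion objects are $\lambda$-complete, and they form an ideal among the finite ones.

A bigraded group is \emph{$d$-flat} if there is a $b$ such that it vanishes whenever $m-ds<-b$. If $X$ is $\lambda$-complete and $H^*(A_*;\bar X)$ is $d$-flat with $d>0$, then $\pi_{*,*}X$ is $d$-flat.

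Let $\cJ_d$ be the class of compact $X\in\cD(A_*)$ for which $H^*(\Gamma;X)$ is $d$-flat for all finite admissible $\Gamma$, with a $b$ that does not depend on $\Gamma$. By \eqref{restr} the same bound then holds for $\Gamma=A_*$. The class $\cJ_d$ is a thick ideal, and $\FF_2\in\cJ_0$.

\begin{lemma}\label{finite}
Let $X\in\cJ_d$, and let $\Gamma$ be finite admissible with all generators of stem less than $d$. Then $H^*(\Gamma;X)$ is finite dimensional.
\end{lemma}
\begin{proof}
By Lemma~\ref{dominate} with $h=0$, each $H^{*,s}(\Gamma;X)$ is finite dimensional. It vanishes for $s\ll0$ and is concentrated in $m\le(d-1)s+b'$ for some $b'$. Since also $m\ge ds-b$, only finitely many $s$ occur.
\end{proof}

\subsection{Self maps}
We will need the following result of Wilkerson and Hopkins--Smith \cite[Thm.~4.13]{hs}. If $\Gamma\to\Gamma'$ is a surjection of finite connected commutative Hopf algebras over $\FF_2$, then every class in $H^*(\Gamma';\FF_2)$ has a power that is restricted from $H^*(\Gamma;\FF_2)$.

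\begin{lemma}\label{selfmap}
Let $z$ be a generator of stem $d$, and let $d^+$ be the next larger stem of a generator. If $d=0$ let $V=\bS$. Otherwise let $V$ be finite torsion with $\bar V\in\cJ_d$. Then for some $e\ge1$ there is a map
\[
  \theta:\Sigma^{ed,e}V\to V
\]
whose cofibre $W$ is finite torsion and has $\bar W\in\cJ_{d^+}$.
\end{lemma}
\begin{proof}
Let $z=\xi_t^{2^j}$ have level $l$, and let $z_i=\xi_i^{2^{l-i}}$ for $1\le i\le t$, so that $z_t=z$. In every admissible quotient of $A\lev l/(z_1,\ldots,z_{i-1})$ the element $z_i$ is zero or removable. Put
\[
  N=A\lev l/(z_1,\ldots,z_{t-1}).
\]

We first construct a $\theta$ such that $\bar\theta$ restricts over $N$ to multiplication by $[z]^e$. For $d=0$ we take $\theta=\tilde2$. So let $d>0$, and consider the algebra $R=V\otimes V^\vee$. It is finite torsion and $\bar R\in\cJ_d$. By \eqref{restr} we can choose $r\ge l$ so large that
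\[
  H^{m,s}(A_*;\bar R)\to H^{m,s}(A\lev r;\bar R)
\]
is bijective for $m-ds\le0$. Some power of $[z]$ extends from $N$ to a class $y\in H^*(A\lev r;\FF_2)$. The image of $y$ in $H^*(A\lev r;\bar R)$ is central and lies on the line $m=ds$. It therefore lifts to a class $y'\in H^*(A_*;\bar R)$ which commutes with all classes in the region $m-ds\le0$.

In the Bockstein spectral sequence, a differential of length $i$ on a power of $y'$ has its target on the line $m-ds=-1-di$. The target thus commutes with $y'$, and the square of that power survives to the next page. For large $i$ the whole line is zero. So some power of $y'$ is a permanent cycle. As $R$ is $\lambda$-complete, this power lifts to the desired $\theta$.

It remains to show that $\bar W\in\cJ_{d^+}$. Generators of level greater than $l$ have stem at least $d^+$. By Lemma~\ref{dominate} it is therefore enough to prove that $H^*(\Gamma;\bar W)$ is $d^+$-flat for each of the finitely many admissible quotients $\Gamma$ of $A\lev l$. Let $\Gamma^i=\Gamma/(z_1,\ldots,z_i)$.

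By Lemma~\ref{finite}, $H^*(\Gamma\lev{l-1};\bar V)$ is finite dimensional. The generators of $\Gamma^t$ of level $l$ have stem at least $d^+$. So $H^*(\Gamma^t;\bar V)$ is $d^+$-flat by Lemma~\ref{dominate}.

Next, $\Gamma^{t-1}$ is a quotient of $N$. If $z\ne0$ in $\Gamma^{t-1}$, then over $\Gamma^{t-1}$ the object $\bar W$ is built from $e$ shifted copies of the cofibre of $[z]$ on $\bar V$. The cohomology of that cofibre is $H^*(\Gamma^t;\bar V)$. If $z=0$, then $\Gamma^{t-1}=\Gamma^t$ and $\bar W$ is built from two copies of $\bar V$. In both cases $H^*(\Gamma^{t-1};\bar W)$ is $d^+$-flat.

Finally let $i<t$, with $z_i\neq0$ in $\Gamma^{i-1}$. We have $d(z_i)<d$ and $\bar W\otimes\bar W^\vee\in\cJ_d$. Hence some power $[z_i]^E$ is zero on $\bar W$ over $\Gamma^{i-1}$. Now \eqref{back} shows that $d^+$-flatness passes from $\Gamma^i$ to $\Gamma^{i-1}$. This brings us back to $\Gamma^0=\Gamma$.
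\end{proof}

\subsection{Definition and first properties}
Fix $h\ge2$ and put
\[
  M=2^h-2,\qquad D=h2^{h+1},\qquad \gamma(m,s)=m-Ms .
\]
A generator $z$ has $\gamma(\bd z)\le0$ if its level is at most $h$, and $\gamma(\bd z)\ge1$ otherwise. The top degree of $A\lev h$ is at most $D$.

We apply Lemma~\ref{selfmap} to the generators of level at most $h$, in the order of their stems. This gives objects $V_0=\bS,V_1,\ldots,V_k=:V$, where $V_i$ is the cofibre of a self map $\theta_i$ of $V_{i-1}$. The bidegree of $\theta_i$ has $\gamma\le0$, and $\bar V\in\cJ_{M+1}$.

Finite localization \cite{finloc} away from $V$ gives a cofibre sequence
\[
  U\to\bS\to T
\]
in which $U$ lies in the localizing subcategory generated by the bigraded shifts of $V$, and $T\otimes V=0$.

\begin{lemma}\label{type}
The kernel of $\pi_m\to\pi_m(\lambda^{-1}T)$ is contained in $C^h\pi_m$.
\end{lemma}
\begin{proof}
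Let $\Gamma=\FF_2[\xi_h]/(\xi_h^2)$. Connective Morava $K$-theory has homology $H_*k(h-1)=A_*\square_\Gamma\FF_2$. So the reduction of $V\otimes\nu k(h-1)$ has cohomology $H^*(\Gamma;\bar V)$, which is finite dimensional by Lemma~\ref{finite}. By $\lambda$-completeness, $k(h-1)_m(\lambda^{-1}V)=0$ for large $m$.

The finite spectrum $\lambda^{-1}V$ is thus $K(h-1)$-acyclic, so it has type at least $h$ \cite[3.3.7]{orange}. Hence $\lambda^{-1}U$ is a filtered colimit of finite spectra of type at least $h$. Every element of the kernel factors through one of them.
\end{proof}

\begin{lemma}\label{flat}
The groups $\pi_{*,*}U$ are $M$-flat, and so are the groups $H^*(\Gamma;\bar U)$ for $\Gamma$ finite admissible or $\Gamma=A_*$.
\end{lemma}
\begin{proof}
The endomorphism algebra of $V\otimes V_{i-1}$ is finite torsion with reduction in $\cJ_{M+1}$. Its homotopy is therefore $(M+1)$-flat, so $1\otimes\theta_i$ is nilpotent. It follows that $V\otimes\theta_i^{-1}V_{i-1}=0$, and hence $U\otimes\theta_i^{-1}V_{i-1}=0$.

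We show by downward induction that $\pi_{*,*}(U\otimes V_i)$ is $M$-flat. For $i=k$ we have $U\otimes V=V$ and the claim is clear. Now let $x$ be a nonzero element of $\pi_{*,*}(U\otimes V_{i-1})$. By what we just saw, there is a last nonzero element $x'$ among the $\theta_i^ax$, and $\gamma(x')\le\gamma(x)$. This $x'$ is the boundary of a nonzero element $x''\in\pi_{*,*}(U\otimes V_i)$ with
\[
  \gamma(x'')\le\gamma(x)+M+1 .
\]
So $\gamma(x)$ is bounded below. The case $i=0$ is our claim. The same argument applies to $H^*(\Gamma;\bar U\otimes\bar V_i)$.
\end{proof}

The vanishing lines in this Lemma depend on the periods of the $\theta_i$. We now remove that dependence.

\begin{lemma}\label{tprops}
Let $\Gamma$ be finite admissible or $\Gamma=A_*$, and let $\beta=(m,s)$.
\begin{enumerate}
\item $H^\beta(\Gamma;\bar U)=0$ if $\gamma(\beta)<-D$.
\item $H^\beta(\Gamma;\bar T)=0$ if $\gamma(\beta)<-D$ and $\min(m,s)<0$.
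\item If $\Gamma$ is finite and $\Gamma\lev h=\FF_2$, then $H^*(\Gamma;\bar T)=0$.
\item Let $\Gamma$ be finite with at most $g$ generators. If $B\ge D$, $\gamma(\beta)\le B$ and $|s|\le B$, then
\[
  \dim H^\beta(\Gamma;\bar T)\le2(5B)^g .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Assume first that $\Gamma=\Gamma\lev h$. Then $H^*(\Gamma;\bar V)$ is finite dimensional by Lemma~\ref{finite}, so over $\Gamma$ the object $\bar V$ is a finite complex of cofree comodules. Its underlying complex of vector spaces is not acyclic. Indeed, each $\bar\theta_i$ has positive cohomological degree, so it is nilpotent on the underlying bounded complex and its cofibre is nonzero.

It follows that $\bar V\otimes\Gamma$ is a nonzero sum of shifts of $\Gamma$. So $\bar V$ and $\Gamma$ generate the same localizing ideal of $\cD(\Gamma)$. Consequently $\bar U$ is a projective resolution of $\FF_2$ and $\bar T$ is a Tate resolution. In particular, $\bar T=0$ over $\Gamma=\FF_2$.

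The minimal projective resolution of $\FF_2$ is dual to the minimal injective one. If $D'\le D$ is the top degree of $\Gamma$, this gives
\begin{equation}\label{dual}
  H^{m,s}(\Gamma;\bar U)\cong H^{-D'-m,\,-s}(\Gamma;\FF_2)^* .
\end{equation}
The dimension of this group is at most the number of monomials of length $-s$ in the generators of $\Gamma$. These generators have stem at most $M$, so the group is zero unless $\gamma(m,s)\ge-D$.

Now let $\Gamma$ be any finite admissible quotient. By Lemma~\ref{flat} we can apply Lemma~\ref{dominate} to $\bar U$. Together with \eqref{dual} it bounds $\dim H^\beta(\Gamma;\bar U)$ by the number of pairs $(\mu,\mu')$ of the following kind. Here $\mu$ is a monomial of some length $a$ in the generators of $\Gamma$ of level greater than $h$, $\mu'$ is a monomial of some length $a'$ in the other generators of $\Gamma$, and
\begin{equation}\label{pairs}
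  a\le\gamma(\beta)+D,\qquad a'=a-s .
\end{equation}
This proves (1) for finite $\Gamma$. By Lemma~\ref{flat} and \eqref{restr}, $H^\beta(A_*;\bar U)$ embeds in $H^\beta(A\lev r;\bar U)$ for large $r$. So (1) also holds for $A_*$.

We next use the exact sequence
\begin{equation}\label{les}
  H^{m,s}(\Gamma;\bar U)\to H^{m,s}(\Gamma;\FF_2)\to H^{m,s}(\Gamma;\bar T)\to H^{m-1,s+1}(\Gamma;\bar U).
\end{equation}
It shows that (1) implies (2). By (2) we can apply Lemma~\ref{dominate} to $\bar T$, and this gives (3). In the situation of (4), the second term of \eqref{les} has dimension at most $(B+1)^g$. By \eqref{pairs} the last term has dimension at most $(4B+1)^g$.
\end{proof}

\section{The size of \texorpdfstring{$T$}{T}}\label{secT}

\subsection{The estimate}

\begin{lemma}\label{count}
For $2\le h\le L$ one has
\[
  \sum_{0<m\le2^L}\ \sum_{s\ge0}\ \dim H^{m,s}(A_*;\bar T)\le2^{125\,hL^2}.
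\]
\end{lemma}
\begin{proof}
Put $r=3L+1$ and $q=hr$. Then $r\ge7$, $q\le r^2$ and
\[
  2^L+1+M+D<2^r .
\]
Fix $\beta=(m,s)$ with $0<m\le2^L$ and $s\ge0$. By Adams's theorem \cite{adams}, $H^{m,s}(A_*;\FF_2)=0$ for $0<m<2s-3$. In view of \eqref{les} and Lemma~\ref{tprops}(1) we may therefore assume $s\le2^r$.

The first term of \eqref{restr} for $X=\bar T$ is built from groups $H^{m',s-1}(A_*;\bar T)$ with $m'\le m+1-2^r$. These vanish by Lemma~\ref{tprops}(2). So $H^\beta(A_*;\bar T)$ embeds in $H^\beta(A\lev r;\bar T)$.

Starting from $A\lev r$ we now remove all powers of $\xi_1$, then all powers of $\xi_2$, and so on up to $\xi_h$. In each step we take the highest power $z=\xi_t^{2^j}$ that is still nonzero. It is removable because $\xi_1=\cdots=\xi_{t-1}=0$ at that stage. There are at most $q$ steps. The last quotient has no generators of level at most $h$, so its cohomology with coefficients in $\bar T$ vanishes by Lemma~\ref{tprops}(3).

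Let $\Gamma\to\Gamma'=\Gamma/(z)$ be one of the steps, and put
\[
  E_0=r2^r,\qquad E_1=2r^32^r .
\]
If the level $\rho$ of $z$ is at most $h$, Lemma~\ref{pivot} shows that $[z]^{E_0}H^{\beta'}(\Gamma;\bar T)$ is a subquotient of $H^{\beta'}(\Gamma[\rho];\bar T)$. So \eqref{forth} gives, for every bidegree $\beta'$,
\begin{equation}\label{stepa}
\begin{split}
  \dim H^{\beta'}(\Gamma;\bar T)\le{}&\dim H^{\beta'}(\Gamma[\rho];\bar T)\\
  &+\sum_{0\le e<E_0}\dim H^{\beta'+e\bd z+(d(z)+1,0)}(\Gamma';\bar T).
\end{split}
\end{equation}
If the level of $z$ is greater than $h$, then $\gamma(\bd z)\ge1$. So \eqref{back} and Lemma~\ref{tprops}(2) give
\begin{equation}\label{stepb}
  \dim H^{\beta'}(\Gamma;\bar T)\le\sum_{0\le e<E_1}\dim H^{\beta'-e\bd z}(\Gamma';\bar T),
\end{equation}
provided that $\beta'=(m',s')$ satisfies
\begin{equation}\label{proviso}
  s'<E_1,\qquad\gamma(\beta')+D<E_1 .
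\end{equation}

We expand $\dim H^\beta(A\lev r;\bar T)$ by means of these two inequalities and keep track of the bidegrees. At the start, $\gamma\le2^r$ and $0\le s\le2^r$. A step \eqref{stepa} raises $\gamma$ by at most $M+1$ and raises $s$ by an amount in $[0,E_0)$. A step \eqref{stepb} does not raise $\gamma$ and lowers $s$ by an amount in $[0,E_1)$. Hence all bidegrees that occur satisfy
\[
  \gamma(\beta')\le(r^2+1)2^r,\qquad -2r^52^r\le s'\le(r^3+1)2^r .
\]
In particular, \eqref{proviso} always holds. Moreover $\gamma(\beta')$, $|s'|$, $D$, $E_0$ and $E_1$ are all at most $B:=2^{4r}$.

After the last step we are left with at most $qB^q$ terms of the form $\dim H^{\beta'}(\Gamma[\rho];\bar T)$ with $\rho\le h$. The generators $\xi_t^{2^j}$ of such a $\Gamma[\rho]$ have $t\le r$ and $j<h$, so there are at most $q$ of them. By Lemma~\ref{tprops}(4),
\[
  \dim H^\beta(A_*;\bar T)\le qB^q\cdot2(5B)^q\le2^{9qr}.
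\]
There are at most $2^L(2^r+1)\le2^{qr}$ bidegrees $\beta$ to consider. Since $r\le\frac72L$, we have $10qr=10hr^2\le125\,hL^2$.
\end{proof}

\subsection{Proof of the Theorems}

\begin{proof}[Proof of Theorem~\ref{upper}]
Fix $0<m\le n$, and let $G^s$ be the image of $\pi_{m,s}T$ in $\pi_m(\lambda^{-1}T)$. Then $G^s/G^{s+1}$ is a subquotient of $H^{m,s}(A_*;\bar T)$.

For large $s$ we have $\pi_{m-1,s+1}U=0$ by Lemma~\ref{flat}. Then $\pi_{m,s}\bS\to\pi_{m,s}T$ is onto, so $G^s$ is the image of $F^s\pi_m$. Since $\pi_m$ is finite and its Adams filtration is separated, $G^s=0$ for large $s$.

The image of $\pi_m=F^0\pi_m$ is contained in $G^0$. With Lemma~\ref{type} we obtain
\[
  \ell(\pi_m/C^h\pi_m)\le\ell(G^0)\le\sum_{s\ge0}\dim H^{m,s}(A_*;\bar T).
\]
The first claim now follows from Lemma~\ref{count}.

If $s>(n+D)/M$ and $m\le n$, then $H^{m,s}(A_*;\bar U)=0$ by Lemma~\ref{tprops}(1). By \eqref{les} the Adams $E_2$-term embeds in $H^{m,s}(A_*;\bar T)$ in these bidegrees. So the second claim also follows from Lemma~\ref{count}.
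\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L=\lceil\log n\rceil$ and $h=\lfloor L/7000\rfloor$. For large $n$ we have
\[
  h\ge\lceil c\log n\rceil,\qquad (n+h2^{h+1})/(2^h-2)<n^{1-c}.
\]
By Theorem~\ref{upper}, the first and the third group then have length at most $2^{L^3/56}$.

For the second group we use the May bound. Generators of stem at most $n$ have level at most $L+1$, so for large $n$ there are at most $L^2$ of them. The length of the second group is therefore at most $\lceil n^c\rceil^{L^2}$, which is less than $2^{L^3/56}$.

On the other hand, $\log\ell(\Pi(n))\ge(\frac1{48}-o(1))L^3$ by Lemma~\ref{lower} below. The Theorem follows since $\frac1{48}-\frac1{56}>c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{infinite}]
By Theorem~\ref{main}, each $C^h\pi_*$ is nonzero. Every nonzero element has finite height, so infinitely many heights occur.

Let $\alpha$ have height exactly $h$, and factor it through a map $u:X\to S$ with $X$ finite of type at least $h$. Then the type of $X$ is exactly $h$. If $u\circ v^e$ were zero, $\alpha$ would factor through the cofibre of $v^e$. That cofibre has type $h+1$, which is a contradiction.
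\end{proof}

\appendix
\section{The Thom spectra \texorpdfstring{$y(k)$}{y(k)} and a lower bound}

We still have to show that $\Pi(n)$ is large. The description of $y(k)$ in terms of a triple loop space and its Snaith splitting is due to Mahowald, Ravenel and Shick \cite{mrs}, who also noted the collapse of its Adams spectral sequence in low dimensions. The idea of comparing the size of $\pi_*S$ with that of $\pi_*y(k)$ is from Burklund \cite{burklund}, who used conjectural information on $y(k)$ in high dimensions. We need only the low dimensions, and we give a direct argument there.

Let $k\ge2$ and $N=2^{k+1}$. Mahowald \cite{mahowald} showed that $H\FF_2$ is a Thom spectrum over $\Omega^2S^3$. Looping the James fibration gives a $2$-local fibre sequence
\[
  \Omega J_{2^k-1}S^2\to\Omega^2S^3\to\Omega^2S^{N+1},
\]
and $y(k)$ is the Thom spectrum over the fibre. It is a connective ring spectrum with $\pi_0=\FF_2$, and its mod $2$ homology is a polynomial algebra on $k$ generators of positive degree \cite[\S2.1]{akq}.

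The fibrewise Thom spectra form a local system on $\Omega^2S^{N+1}$ with fibre $y(k)$ and colimit $H\FF_2$. In other words, $y(k)$ is a module over $R=\Sigma^\infty_+\Omega^3S^{N+1}$ and
\begin{equation}\label{thom}
  y(k)\otimes_RS\simeq H\FF_2 .
\end{equation}

The ring $R$ is the free $E_3$-algebra on $S^{N-2}$ \cite{geom}. It is therefore graded by weight, $R=\bigoplus_{w\ge0}R_w$, and the augmentation is the projection onto $R_0=S$. By \cite[Ch.~III]{clm}, $H_*R$ is the polynomial algebra on the classes $Q_1^aQ_2^b\iota$ with $a,b\ge0$. Such a class has weight $2^{a+b}$ and degree $2^{a+b}N-2^a-1$. It follows that for $w>0$ the homology $H_*R_w$ is concentrated in the degrees $[wN-2w,\,wN-2]$.

\begin{lemma}\label{embed}
For $w=N/4$, the group $H_*R_w$ embeds in $\bigoplus_{m\le4^k}\pi_my(k)$.
\end{lemma}
\begin{proof}
Let $Y_i=y(k)\otimes_RR_{\ge i}$, so that $Y_0=y(k)$. The ring $R$ acts on $R_{\ge i}/R_{\ge i+1}=R_i$ through its augmentation. So \eqref{thom} gives
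\[
  Y_i/Y_{i+1}\simeq H\FF_2\otimes R_i .
\]
Let $wN-2w\le m\le wN-2$. The spectrum $Y_{w+1}$ has no homotopy below degree $(w+1)(N-2)\ge wN$. Hence $\pi_mY_w=H_mR_w$.

The spectrum $Y_0/Y_w$ has no homotopy above degree $(w-1)N$, which is less than $m$. Hence $\pi_mY_w\to\pi_mY_0$ is injective. Finally note that $wN=4^k$.
\end{proof}

\begin{lemma}\label{lower}
One has $\log\ell(\Pi(n))\ge\big(\frac1{48}-o(1)\big)(\log n)^3$.
\end{lemma}
\begin{proof}
Let $k=\lfloor\frac12\log n\rfloor$ and $w=2^{k-1}$. The algebra $H_*R$ has $i+1$ polynomial generators of weight $2^i$. There are at most $k^2$ of them with $1\le i\le k-1$. Give each of these an exponent between $0$ and $2^{k-1-i}/k^2$. The resulting monomial has weight at most $w$, and we can raise its weight to exactly $w$ by multiplying with a power of $\iota$. Therefore
\[
  \log\dim H_*R_w\ge\sum_{i=1}^{k-1}(i+1)(k-1-i)-2k^2\log k=\frac{k^3}6-O(k^2\log k).
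\]

The mod $2$ homology of $y(k)$ in degrees up to $4^k$ has dimension at most $(4^k+1)^k=2^{O(k^2)}$. Its integral homology is annihilated by $2$. So the Atiyah--Hirzebruch spectral sequence $H_*(y(k);\pi_*S)\Rightarrow\pi_*y(k)$ shows that
\[
  \sum_{m\le4^k}\ell(\pi_my(k))\le2^{O(k^2)}\big(1+\ell(\Pi(n))\big).
\]
With Lemma~\ref{embed} we get $\log\ell(\Pi(n))\ge k^3/6-O(k^2\log k)$.
\end{proof}

\end{document}
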